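\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}{\noindent{\bf Proof :} }
\newcommand{\qed}{\hfill $\Box$ \medskip}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.} }

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\begin{document}

\title{Existence and uniqueness of special Lagrangian submanifolds
of $\C^n$ with prescribed poles and residues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Two questions lie behind much of the work on complete minimal submanifolds
with planar ends. Which asymptotic data can be prescribed? How much of the
submanifold can be recovered from them? For surfaces in $\C^2$, complex
analysis settles an important case of both. The graph of
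\begin{equation}\label{eq:rational}
z\longmapsto \frac{m_1}{\bar z-\bar z_1}+\dots+\frac{m_k}{\bar z-\bar z_k}
\end{equation}
is area minimizing and has one horizontal end and $k$ parallel vertical ends.
The poles $z_j$ and the residues $m_j$ can be chosen at will, and they
determine the surface.

\medskip

In dimension $n\geq 3$, the role of the case $k=1$ is played by the hyperbola
of Harvey and Lawson \cite{HL1} and, more generally, by the Lawlor necks
\cite{Law}. Arezzo and Pacard \cite{AP} looked for analogues of
(\ref{eq:rational}) with $k\geq 2$. They obtained minimal submanifolds by
gluing small hyperbolas at the points where one plane meets $k$ others, under
a nondegeneracy assumption, and they asked whether special Lagrangian planes
can be desingularized by special Lagrangian submanifolds. The gluing theorems
of Butscher \cite{But}, Y.-I. Lee \cite{YLee}, Joyce \cite{Joy} and, for
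configurations of planes, Pacini \cite{Pac} do this when the necks are small.

Uniqueness is known for two ends. Imagi, Joyce and Oliveira dos Santos
\cite{IJO} characterized the Lawlor necks among exact special Lagrangian
submanifolds. J. Lee \cite{JLee} weakened the hypotheses, and X. Li and
Z. Wang \cite{LW} recently characterized them among all stationary integral
cycles. For three or more planar ends, we know of no general existence theorem
for necks of arbitrary size, and of no uniqueness theorem.

\medskip

We show here that the whole picture offered by (\ref{eq:rational}) survives in
every dimension. The only change is that the residues must be positive real
numbers. No smallness or symmetry is assumed, and no gluing is used.

\medskip

To state the results, write $z=x+iy\in\C^n$, where $n\geq3$ throughout. For a
real symmetric matrix $S$ with eigenvalues $\lambda_1,\dots,\lambda_n$, set
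\[
F(S):=\sum_i\arctan\lambda_i,\qquad \Theta:=\frac{(n-2)\pi}{2},\qquad
\varphi+i\psi:=e^{-i\Theta}\,dz_1\wedge\dots\wedge dz_n .
\]
By special Lagrangian we mean calibrated by $\varphi$. Fix a symmetric matrix
$B$ with $F(B)=\Theta$, and consider the two planes
\[
Q:=\{y=Bx\},\qquad P:=\{x=0\},
\]
oriented so that they are special Lagrangian. Up to isometry and a global
change of orientation, these are exactly the pairs of transverse planes for
which equality holds in the angle criterion, that is, the pairs of ends of
Lawlor necks (see \cite[\S 2.1]{LW}). Planes parallel to $P$ are called
vertical.

\begin{theorem}\label{th:1}
Let $x_1,\dots,x_k\in\R^n$ be distinct and let $m=(m_1,\dots,m_k)\in(0,\infty)^k$.
There exists a properly embedded special Lagrangian submanifold $\Sigma_m$ of
$\C^n$ with the following properties.
\begin{enumerate}
\item[(i)] $\Sigma_m$ is the graph of the gradient of a function on
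$\R^n\setminus\{x_1,\dots,x_k\}$. It is complete, has finite total curvature,
and is diffeomorphic to $S^n$ with $k+1$ points removed.
\item[(ii)] One end of $\Sigma_m$ is asymptotic to $Q$. The others are given,
as $|y|\to\infty$, by
\begin{equation}\label{eq:pole}
x=x_j+m_j\,\frac{y}{|y|^n}+O(|y|^{-n}),\qquad j=1,\dots,k .
\end{equation}
\item[(iii)] As $\e\to0$, $\Sigma_{\e m}$ converges as a current to
$Q+\sum_j(x_j+P)$, and $\e^{-1/n}(\Sigma_{\e m}-x_j-iBx_j)$ converges to a
Lawlor neck.
\end{enumerate}
\end{theorem}

We call the $x_j$ the poles and the $m_j$ the residues. The next result says
that nothing else occurs, even if singularities and arbitrary topology are
allowed.

\begin{definition}\label{de:ends}
A stationary integral $n$-cycle $T$ has $k+1$ planar ends if, outside a compact
set, it is the sum of $k+1$ minimal graphs. Each lies over the exterior of a
ball in an oriented plane $E$, and is the graph of a map $w$ into $E^\perp$ with
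\[
w(t)=a+b\,|t|^{2-n}+O(|t|^{1-n}).
\]
We say that this end is parallel to $E$, and we call $b$ its flux.
\end{definition}

Expansions of this kind are always understood to be differentiable term by
term. The ends of a complete immersed minimal submanifold of finite total
curvature have this form \cite{And}.

\begin{theorem}\label{th:2}
Let $T$ have $k+1$ planar ends, one parallel to $Q$ and $k$ parallel to $P$.
Assume either that $T$ is area minimizing, or that the flux of each end
vanishes. Then, after a translation, $T$ is the sum of some vertical planes and
of either $Q$ or one of the submanifolds of Theorem~\ref{th:1}. Each of these
submanifolds is uniquely determined by its poles and residues.
\end{theorem}

There is a second natural set of parameters. The form $(y-Bx)\cdot dx$ is
closed on any Lagrangian submanifold, and vanishes on $Q$ and on vertical
planes. Let $c_j$ be its integral along a path in $\Sigma_m$ from the end
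asymptotic to $Q$ to the $j$-th vertical end. These periods do not change under
compactly supported Hamiltonian isotopies.

\begin{theorem}\label{th:3}
For fixed poles, $m\mapsto c=(c_1,\dots,c_k)$ is a homeomorphism from
$(0,\infty)^k$ onto an open convex subset of $\R^k$. Each $m_j^{1/(n-1)}$ is a
concave function of $c$.
\end{theorem}

The proofs rest on the special Lagrangian equation with critical phase,
\begin{equation}\label{eq:sl}
F(D^2U)=\Theta ,
\end{equation}
which for $n=3$ is the admissible branch of $\sigma_2(D^2U)=1$. We need, and
obtain, a complete description of its isolated singularities.

\begin{theorem}\label{th:4}
Let $U$ be a smooth solution of (\ref{eq:sl}) in a punctured neighborhood of
$p\in\R^n$. Then $U$ extends continuously to $p$. Either this extension is
smooth, or the graph of $\nabla U$ near $p$ is an end of the form
$x=p+m\,y/|y|^n+O(|y|^{-n})$ with $m>0$.
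\end{theorem}

Several ideas come from earlier work. Li and Wang \cite{LW} observed that a
Lawlor neck is the gradient graph of a solution $U$ of (\ref{eq:sl}) with one
singular point. They discovered the trace inequality of Lemma~\ref{le:trace},
and applied it to the function $2U(x)-x\cdot y$. Their theorem is the case
$k=1$ of Theorem~\ref{th:2}, whose proof follows their strategy. The first step
of that proof adapts an argument of J. Lee \cite{JLee}. The new points are the
construction of solutions with arbitrary poles and residues,
Theorem~\ref{th:4}, and the inequality of Proposition~\ref{pr:main}, which
compares any cycle with any solution. The construction is modelled on Lelong's
Green function with several poles \cite{Lel} and on the potential theory of
Hessian equations \cite{TW,Lab}. For the Monge--Amp\`ere equation, solutions
with finitely many singular points were classified in \cite{GMM,JX}.

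\medskip

Two problems remain open. Our method needs the $k$ vertical planes to be
parallel, and we do not treat general configurations of special Lagrangian
planes. We also do not know whether the last hypothesis of Theorem~\ref{th:2}
(area minimizing, or zero fluxes) can be dropped when $k\geq2$.

\section{Comments and examples}

\subsection{The configurations of Arezzo and Pacard}

The planes considered in \cite{AP} are $\R^n$ and
\[
x_j+\Big(\cos\frac\pi n+i\sin\frac\pi n\,{\cal R}_j\Big)\R^n,\qquad
{\cal R}_j\in O(n),
\]
oriented as ends of hyperbolas. Such a plane is Lagrangian exactly when
${\cal R}_j$ is symmetric. In that case $dz_1\wedge\dots\wedge dz_n$ takes on it
the value $-\exp(i\pi\tr{\cal R}_j/n)$. So it has the same phase as $\R^n$
exactly when ${\cal R}_j=\pm I$. Hypothesis (H1) of \cite{AP}, which makes the
$k$ planes disjoint, then forces all the ${\cal R}_j$ to be equal. Up to
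isometry, this is our configuration with $B=\cot(\pi/n)\,I$.

Theorems~\ref{th:1} and \ref{th:2} therefore find all the special Lagrangian
submanifolds with planar ends asymptotic to these configurations. The
interaction matrix $\Gamma$ of \cite{AP} vanishes in this case, so the
hypotheses (H2) and (H3) made there are not necessary for a desingularization
to exist.

\subsection{Comments on the assumptions}

The fluxes of the ends of a stationary cycle add up to $0$. When $k=1$ they lie
in $P^\perp$ and $Q^\perp$, so both vanish, and the last hypothesis of
Theorem~\ref{th:2} is automatic.

When $k\geq2$, it is not enough to prescribe the tangent cone at infinity.
Indeed
\[
N:=\{\,y_1-iy_2=(x_1+ix_2)^2,\ x_3=\dots=x_n=0\,\}
\]
is special Lagrangian, and $Q+N$ has tangent cone $Q+2P$ at infinity. Here, and
only here, the $x_i$ denote the coordinates of $x$.

\section{The special Lagrangian equation with critical phase}

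If the eigenvalues of $S$ are written $\cot\alpha_i$ with $\alpha_i\in(0,\pi)$,
then $F(S)=\Theta$ means $\sum_i\alpha_i=\pi$. The graph of $\nabla U$ is
special Lagrangian whenever $U$ solves (\ref{eq:sl}). We set
\[
M_S:=\begin{pmatrix}2S&-I\\-I&0\end{pmatrix},
\]
so that the Hessian of $2U(x)-x\cdot y$ is $M_{D^2U}$.

\subsection{The trace inequality}

The following is Lemma 3.1 of \cite{LW}, up to the reflection $y\mapsto -y$. We
include a different proof, based on Wirtinger's inequality.

\begin{lemma}\label{le:trace}
If $F(S)\geq\Theta$ and $E$ is a special Lagrangian plane, then
$\tr_EM_S\geq0$. Equality holds only if $E=P$ or $E=\{y=Sx\}$.
\end{lemma}

\pf There are an orthonormal basis $(e_l)$ of $\R^n$ and angles
$\beta_l\in[0,\pi)$ such that $E$ is spanned by the vectors
$(\sin\beta_l+i\cos\beta_l)\,e_l$. The phase condition gives
$\sum\beta_l\in\pi\mathbb Z$. In this basis,
\begin{equation}\label{eq:trace}
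\tr_EM_S=2\sum_l\big(S_{ll}\sin^2\beta_l-\sin\beta_l\cos\beta_l\big).
\end{equation}
Subtracting a positive multiple of $I$ from $S$ decreases this quantity,
strictly if $E\neq P$. So we may assume $F(S)=\Theta$.

Suppose first that $S_{ll}=\cot\alpha_l$, with $\alpha_l>0$ and
$\sum\alpha_l=\pi$. With $\theta_l:=2\beta_l-\alpha_l$, we get
\[
\tr_EM_S=\sum_l\frac{\cos\alpha_l-\cos\theta_l}{\sin\alpha_l}.
\]
Put $t_l:=\alpha_1+\dots+\alpha_l$. Let $w:[0,\pi]\to\C$ be the continuous
function with $w(0)=1$ and $w(t_l)=e^{i(\theta_1+\dots+\theta_l)}$ which solves
$w''+w=0$ on each interval $(t_{l-1},t_l)$. Integrating by parts on these
intervals gives
\[
\int_0^\pi\big(|w'|^2-|w|^2\big)=2\tr_EM_S .
\]
Since $\sum\theta_l\equiv\pi$ modulo $2\pi$, we have $w(\pi)=-w(0)$. The Fourier
series of $w$ thus involves only odd frequencies, and the integral is
nonnegative.

The integral vanishes only if $w=ae^{it}+be^{-it}$. In that case, as $|w|=1$ at
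$n\geq3$ points which are distinct modulo $\pi$, we have $ab=0$. Hence either
$\beta_l=0$ for all $l$, or $\beta_l=\alpha_l$ for all $l$.

In general, the diagonal of $S$ is a convex combination of permutations of its
spectrum, by Birkhoff's theorem, and (\ref{eq:trace}) is affine in this
diagonal. The inequality follows. If equality holds and $E\neq P$, each
permutation which occurs equals $(\cot\beta_l)_l$. The diagonal of $S$ is then a
permutation of its spectrum. So $S$ is diagonal, and $E$ is its graph. \qed

\subsection{Admissible functions}

When $F(S)=\Theta$, we write
\[
L_S:=\tr\big((I+S^2)^{-1}D^2\big).
\]
The trace of $M_{S'}$ on the graph of $S$ is $2\tr((I+S^2)^{-1}(S'-S))$. By
Lemma~\ref{le:trace}, it is nonnegative if $F(S')\geq\Theta$. If $F(S')<\Theta$,
it is negative for the choice $S=S'+tI$, $t>0$, with $F(S)=\Theta$. Thus
$\{F\geq\Theta\}$ is an intersection of half-spaces, which is Yuan's convexity
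theorem \cite{Yua}.

\begin{definition}
A continuous function $V$ on an open subset of $\R^n$ is admissible if
$V-\frac12\,Sx\cdot x$ is subharmonic for $L_S$, for every $S$ with
$F(S)=\Theta$.
\end{definition}

A smooth function is admissible exactly when $F(D^2V)\geq\Theta$.
Admissibility is a local property. It is preserved by maxima, convex
combinations, locally uniform limits, mollification, translations, addition of
affine functions, and the scaling $V\mapsto\lambda^2V(\cdot/\lambda)$.

Let $V$ be admissible and let $U$ be a smooth solution of (\ref{eq:sl}).
Mollifying $V$, we see that
\begin{equation}\label{eq:lin}
L_{D^2U}(V-U)\geq0
\end{equation}
in the viscosity sense. So $V-U$ satisfies the strong maximum principle. We
refer to this as the comparison principle.

\subsection{Two known results}

\noindent{\bf (A)} (\cite{HL2,WrY,WaY}.) On a ball, (\ref{eq:sl}) has a unique
solution with given continuous boundary values, and this solution is real
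analytic in the interior. A locally uniformly bounded sequence of solutions has
a subsequence converging in ${\cal C}^\infty_{loc}$.

\medskip

In particular, if an admissible function is replaced in a ball by the solution
with the same boundary values, it increases and remains admissible.

\medskip

\noindent{\bf (B)} (Savin \cite{Sav}.) Let $G(N,x)$ be nondecreasing in the
symmetric matrix $N$, with $G(0,x)=0$. Assume that, for $|N|\leq\delta$, it is
uniformly elliptic and bounded in ${\cal C}^2$. There is $\e_0>0$, depending only
on $n$, $\delta$, $\alpha\in(0,1)$ and these bounds, such that every solution of
$G(D^2v,x)=0$ in $B_1$ with $|v|\leq\e_0$ satisfies
$\|v\|_{{\cal C}^{2,\alpha}(B_{1/2})}\leq\delta$.

\section{The hyperbola}

From now on,
\[
\gamma:=\frac{n-2}{n-1},\qquad \sigma:=|S^{n-1}|,\qquad
q(x):=\tfrac12\,Bx\cdot x,\qquad t:=(I+B^2)^{1/2}x .
\]
In the variable $t$, the operator $L_B$ is the Laplacian.

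For $m>0$, define a function $R_m$ of $r\geq0$ by $R_m(0)=0$ and
\[
R_m'(r)+ir=(nm)^{1/n}\,\frac{e^{is}}{(\sin ns)^{1/n}},\qquad 0<s<\frac\pi n .
\]
The imaginary part increases from $0$ to $\infty$, and we have
$R_m'/r=\cot s$ and $R_m''=\c\mathrm{ot}(\pi-(n-1)s)$. Hence $R_m(|x|)$, which we
also denote by $R_m$, solves (\ref{eq:sl}) away from $0$. Its gradient graph is
the hyperbola of \cite{HL1,AP}. The function $R_m$ is admissible on $\R^n$,
because a point is removable for bounded subharmonic functions.

We put $R_0(r):=\frac12\cot(\pi/n)\,r^2$. For fixed $r>0$, $R_m(r)$ is
continuous and increasing in $m\geq0$. For $m>0$ we have
$R_m(r)=m^{2/n}R_1(m^{-1/n}r)$ and
\begin{equation}\label{eq:R}
R_m(r)=a(m)\,r^\gamma\,(1+o(1)),\qquad a(m):=\frac1\gamma\,m^{1/(n-1)},
\end{equation}
as $r^n/m\to0$, together with the corresponding expansions of the derivatives.

\subsection{The residue of an admissible function}

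Let $V$ be admissible near $p$. For small $r$, let $m(r)$ be the least $m\geq0$
such that $V-V(p)\leq R_m(r)$ on $\partial B_r(p)$. The comparison principle in
the punctured ball gives
\begin{equation}\label{eq:holder}
V(x)-V(p)\leq R_{m(r)}(|x-p|)\qquad\mbox{in }B_r(p).
\end{equation}
This has two consequences. First, a locally bounded family of admissible
functions is locally bounded in ${\cal C}^{0,\gamma}$. Second, $m(r)$ is
nondecreasing in $r$.

\begin{definition}
The residue of $V$ at $p$ is $m_p(V):=\lim_{r\to0}m(r)$.
\end{definition}

If $V\leq V'$ and $V(p)=V'(p)$, then $m_p(V)\leq m_p(V')$. By (\ref{eq:R}), if
$V-V(p)\geq(a(m)+o(1))\,|x-p|^\gamma$, then $m_p(V)\geq m$.

\subsection{A barrier}

We denote by ${\cal A}$ the set of admissible functions $V$ on $\R^n$ such that
$V-q$ tends to $0$ at infinity. By comparison, they all satisfy $V\leq q$. Set
$\nu:=(n-2)/2$.

\begin{lemma}\label{le:barrier}
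There is a constant $C$, depending only on $n$, $B$ and $k$, with the following
property. For any distinct points $x_1,\dots,x_k$ and any $\lambda>0$, there
exists $V\in{\cal A}$ with $m_{x_j}(V)\geq\lambda^n$ for all $j$, and
\[
V\geq q-C\lambda^2\sum_j\big(1+|x-x_j|/\lambda\big)^{-\nu}.
\]
\end{lemma}

\pf We have $L_B(-|t|^{-\nu})=\nu^2|t|^{-\nu-2}$, while the nonlinear terms of
(\ref{eq:sl}) are $O(|t|^{-2\nu-4})$. So $W_1:=q-|t|^{-\nu}$ is admissible for
$|t|\geq\rho$, if $\rho$ is large.

Choose $\kappa$ strictly between $(2\rho)^{-\nu}$ and $\rho^{-\nu}$. For small
$\tau>0$, the admissible function $W_0:=(1-\tau)\,q+\tau R_1-\kappa$ is larger
than $W_1$ near $\{|t|=\rho\}$ and smaller than $W_1$ near $\{|t|=2\rho\}$.
Define $W$ to be $W_0$ for $|t|\leq\rho$, to be $W_1$ for $|t|\geq2\rho$, and to
be their maximum in between. Then $W\in{\cal A}$ is locally Lipschitz away from
$0$, and $W-W(0)\sim\tau a(1)|x|^\gamma$ at $0$. Finally, put
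\[
V:=q+\frac1k\sum_j\mu^2\,(W-q)\Big(\frac{x-x_j}{\mu}\Big).
\]
This is an average of admissible functions, and its residue at each $x_j$ is at
least $(\tau/k)^{n-1}\mu^n$. It remains to take for $\mu$ a suitable fixed
multiple of $\lambda$. \qed

\section{Expansion of the ends}

\subsection{Isolated singularities}

We prove Theorem~\ref{th:4} in the following more precise form.

\begin{proposition}\label{pr:pole}
Let $U$ be a smooth solution of (\ref{eq:sl}) in a punctured neighborhood of
$p$. Then $U$ extends to an admissible function near $p$. Let $m:=m_p(U)$. If
$m=0$, then $U$ is smooth at $p$. If $m>0$, then
\begin{equation}\label{eq:U-pole}
U(x)=U(p)+(a(m)+o(1))\,|x-p|^\gamma ,
\end{equation}
and the graph of $\nabla U$ near $p$ is an end
$x=p+m\,y/|y|^n+O(|y|^{-n})$.
\end{proposition}

\pf We may assume that $p=0$.

\step{1} We first extend $U$. Since $\alpha_i+\alpha_j<\pi$, the sum of any two
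eigenvalues of $D^2U$ is positive. So $U$ is subharmonic on every affine
$2$-plane which misses $0$. As $n\geq3$, every $x\neq0$ lies on such a plane.
Hence $U\leq K:=\max_{\partial B_r}U$ in $B_r\setminus\{0\}$, for $r$ small. It
follows that each $U-\frac12Sx\cdot x$ extends across $0$ as a subharmonic
function for $L_S$. The mollifications $U_\e$ of $U$ are therefore admissible
and uniformly bounded above.

They are also uniformly bounded below on $B_{r/4}$. Otherwise
$U_\e(p_\e)\to-\infty$ along a sequence, with $p_\e\in B_{r/4}$. Define $m_\e$ by
$R_{m_\e}(r/2)=K-U_\e(p_\e)$. By (\ref{eq:R}), the ratio
$R_{m_\e}(r/4)/R_{m_\e}(r/2)$ tends to $2^{-\gamma}<1$. Then (\ref{eq:holder})
shows that $U_\e\to-\infty$ uniformly on $B_{r/4}(p_\e)$. This is absurd, since
$U_\e\to U$ away from $0$. So the $U_\e$ are equicontinuous near $0$, and $U$ has
an admissible extension.

\step{2} Let $H$ be the solution in a small ball $B_r$ which agrees with $U$ on
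$\partial B_r$. Then $U\leq H$. If $H(0)=U(0)$, comparison in the punctured ball
gives $H\leq U$, so that $U$ is smooth.

Suppose instead that $\delta:=H(0)-U(0)>0$. The function
\[
V:=H-\delta+\tau\,(R_1-H+H(0))
\]
is admissible for $0<\tau<1$, and $V(0)=U(0)$. For small $\tau$ we have $V\leq U$
on $\partial B_r$, hence in $B_r$. Therefore $m\geq m_0(V)>0$. This proves that
$U$ is smooth when $m=0$.

\step{3} Assume that $m>0$. For any function $V$, write
$V^r(x):=r^{-\gamma}(V(rx)-V(0))$, and put $\e:=r^{2-\gamma}$. By
(\ref{eq:holder}), the $U^r$ are locally bounded in ${\cal C}^{0,\gamma}$. Let
$U^0$ be a limit as $r\to0$, and let $\Phi:=a(m)|x|^\gamma$. By (\ref{eq:holder})
and (\ref{eq:R}), $U^0\leq\Phi$. By the definition of $m(r)$, equality holds at
some point of the unit sphere.

Rescaling (\ref{eq:lin}), we get
\[
\tr\Big(\big(\e^2I+(D^2R_m^r)^2\big)^{-1}D^2(U^r-R_m^r)\Big)\geq0 .
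\]
Away from $0$, $R_m^r$ converges smoothly to $\Phi$, and $D^2\Phi$ is
invertible. So $U^0-\Phi$ is a viscosity subsolution of a locally uniformly
elliptic linear equation on $\R^n\setminus\{0\}$. The strong maximum principle
gives $U^0=\Phi$. This proves (\ref{eq:U-pole}).

\step{4} The function $v:=U^r-R_m^r$ solves $G_r(D^2v,x)=0$, where
\[
G_r(N,x):=\e^{-1}\big(F(\e^{-1}S)-\Theta\big),\qquad S:=D^2R^r_m(x)+N .
\]
Let $x$ stay in a compact subset of $\R^n\setminus\{0\}$, and let $N$ and $r$ be
small. Then $S$ has $n-1$ positive eigenvalues and one negative eigenvalue, all
bounded away from $0$. Consequently
$G_r=-\e^{-1}\tr\arctan(\e S^{-1})$, and this converges smoothly to the
uniformly elliptic operator $-\tr S^{-1}$. By (B) and interpolation,
$U^r\to\Phi$ in ${\cal C}^2_{loc}(\R^n\setminus\{0\})$.

Now $\nabla\Phi$ is a diffeomorphism of $\R^n\setminus\{0\}$, with inverse
$y\mapsto m\,y/|y|^n$. So, near $0$, $\nabla U$ is a local diffeomorphism and
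$|\nabla U|\sim|\nabla\Phi|$. Two points with the same image have comparable
norms, so the convergence on annuli shows that $\nabla U$ is injective there.
Being also proper, it maps a punctured neighborhood of $0$ onto the exterior of
a compact set. The inverse map satisfies $x=m\,y/|y|^n+o(|y|^{1-n})$, and its
derivative is $O(|y|^{-n})$.

This inverse is the gradient of a function $g$ with $\tr\arctan D^2g=0$. Thus
$\Delta g=O(|y|^{-3n})$. The expansion of decaying solutions of Poisson's
equation, with Schauder estimates for the derivatives, completes the proof.
\qed

\subsection{The end parallel to $Q$}

\begin{lemma}\label{le:infinity}
If $U$ solves (\ref{eq:sl}) outside a compact set and $U-q\to0$ at infinity,
there is $M\in\R$ such that
\begin{equation}\label{eq:infinity}
U=q-\frac{M}{n-2}\,|t|^{2-n}+O(|t|^{1-n}).
\end{equation}
\end{lemma}

\pf By (A), $r^{-2}U(rx)$ converges to $q$ smoothly away from $0$ as
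$r\to\infty$. So $w:=U-q$ solves a linear equation whose coefficients tend to
those of $L_B$, with scale invariant bounds. Near infinity, $|t|^{-\nu}$ is a
supersolution of this equation, whence $w=O(|t|^{-\nu})$. Schauder estimates
then give $L_Bw=O(|D^2w|^2)=O(|t|^{-n-2})$, and the expansion follows. \qed

\subsection{The balancing formula}

Let $T$ be a special Lagrangian cycle with $k+1$ planar ends, one parallel to
$Q$ and $k$ parallel to $P$. After a vertical translation, the first end is
asymptotic to $Q$.

Each end is the graph of a closed $1$-form on a simply connected domain.
Closedness forces the flux to vanish, so the potential of this form is
$O(|z|^{2-n})$, up to an affine function. As above, the first end is then the
gradient graph of a function with an expansion (\ref{eq:infinity}). The other
ends have the form (\ref{eq:pole}). For the moment the $m_j$ are arbitrary real
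numbers, and the $x_j$ need not be distinct.

\begin{lemma}\label{le:balance}
In this situation, $M=m_1+\dots+m_k$.
\end{lemma}

\pf Truncate the ends at radius $\rho$, and span each boundary sphere by a disc
which is a graph, using a cutoff of the potential at scale $\rho$. Since $\psi$
is closed and vanishes on $T$, its integrals over the discs add up to $0$.

On the gradient graph of $q+w$, we have $\psi=(\Delta_tw+O(|D^2w|^2))\,dt$. So
the first disc contributes $\sigma M+o(1)$.

On a graph $x=\xi(y)$, we have $\varphi+i\psi=-\det(I-iD\xi)\,dy$. The
orientation of $P$ is thus $-dy$, and
$\psi=(\operatorname{div}\xi+O(|D\xi|^2))\,dy$. So the $j$-th vertical disc
contributes $-\sigma m_j+o(1)$. \qed

Let $\eta$ be a primitive of $\psi$. The same computation, with Stokes' theorem,
gives the following formula in the setting of Proposition~\ref{pr:pole}:
\begin{equation}\label{eq:flux}
\sigma\,m_p(U)=\Big|\int_{\{y=\nabla U(x),\ |x-p|=r\}}\eta\,\Big| .
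\end{equation}
By (A), the residues of solutions with fixed singular points are therefore
continuous under locally uniform convergence.

\section{Solutions with prescribed residues}

Fix $X:=\{x_1,\dots,x_k\}$. Let ${\cal U}$ be the set of functions in ${\cal A}$
which are smooth solutions of (\ref{eq:sl}) on $\R^n\setminus X$. By comparison,
any $V\in{\cal A}$ and $U\in{\cal U}$ satisfy
\begin{equation}\label{eq:comp}
\sup_{\R^n}\,(V-U)\leq\max\big(0,\max_X(V-U)\big).
\end{equation}
In particular, an element of ${\cal U}$ is determined by its values on $X$.

\begin{lemma}\label{le:lift}
For each $V\in{\cal A}$ there is $\hat V\in{\cal U}$ with $\hat V\geq V$ and
$\hat V=V$ on $X$. Hence $m_{x_j}(\hat V)\geq m_{x_j}(V)$ for all $j$.
\end{lemma}

\pf Let $\hat V$ be the supremum of all $V'\in{\cal A}$ such that $V'\geq V$,
with equality on $X$. This family lies between $V$ and $q$, so it is locally
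equicontinuous. It is also closed under maxima. So $\hat V$ is the locally
uniform limit of an increasing sequence of its members, and belongs to it.
Replacing $\hat V$ by a solution in a closed ball which misses $X$ gives another
member of the family, which is no smaller. Hence $\hat V$ solves (\ref{eq:sl})
in that ball. \qed

\begin{proposition}\label{pr:exist}
For every $m\in[0,\infty)^k$, the set
\[
{\cal S}_m:=\{U\in{\cal U}\,:\,m_{x_j}(U)\geq m_j\ \mbox{ for all } j\}
\]
has a largest element $U_m$, and $m_{x_j}(U_m)=m_j$ for all $j$.
\end{proposition}

\pf The set ${\cal S}_m$ is not empty, by Lemmas~\ref{le:barrier} and
\ref{le:lift}. Let $U,U'\in{\cal S}_m$. At each $x_j$, the function $\max(U,U')$
agrees with one of them and lies above it, so its residue is at least $m_j$. By
Lemma~\ref{le:lift}, some element of ${\cal S}_m$ lies above both $U$ and $U'$.

It follows that $U_m:=\sup{\cal S}_m$ is the locally uniform limit of an
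increasing sequence in ${\cal S}_m$. By (A) and (\ref{eq:flux}), it belongs to
${\cal S}_m$.

Suppose that $m_{x_j}(U_m)>m_j$ for some $j$. Let $V$ be obtained from $U_m$ by
replacing it by a solution in a small ball around $x_j$. Since $U_m$ is not
smooth at $x_j$, Step 2 of the proof of Proposition~\ref{pr:pole} shows that
$V(x_j)>U_m(x_j)$. For $0<\tau<1$, let $U^\tau\in{\cal U}$ be the function which
Lemma~\ref{le:lift} associates with $(1-\tau)U_m+\tau V$.

We have $U^\tau\geq U_m$, with equality at $x_i$ for $i\neq j$. So
$m_{x_i}(U^\tau)\geq m_i$ for these indices. By (\ref{eq:comp}), $U^\tau\to U_m$
uniformly as $\tau\to0$. Hence $m_{x_j}(U^\tau)>m_j$ for small $\tau$, by
(\ref{eq:flux}). Thus $U^\tau\in{\cal S}_m$ and $U^\tau(x_j)>U_m(x_j)$, which is
a contradiction. \qed

We define $\Sigma_m$ to be the graph of $\nabla U_m$ over the complement of
$\{x_j:m_j>0\}$. By Proposition~\ref{pr:pole} and Lemma~\ref{le:infinity}, it is
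a connected, real analytic, properly embedded special Lagrangian submanifold
with the required ends. Its second fundamental form is $O(|z|^{-n-1})$, so its
total curvature is finite. This proves parts (i) and (ii) of
Theorem~\ref{th:1}. Note that $U_0=q$ and $\Sigma_0=Q$.

\section{Minimal cycles with planar ends}

This section contains the proof of Theorem~\ref{th:2}.

\begin{lemma}\label{le:calibrated}
Under the hypotheses of Theorem~\ref{th:2}, $T$ is special Lagrangian.
\end{lemma}

\pf Let $T_\rho$ be obtained by cutting each end above the sphere of radius
$\rho$ in its plane. Span the boundary spheres by discs $D_0,\dots,D_k$, which
are graphs with gradient $O(\rho^{1-n})$. On a plane which is close to a
calibrated one, $\varphi$ differs from $1$ only at second order. So
\[
T_\rho(\varphi)=\sum_jD_j(\varphi)=(k+1)\,|B_\rho|+O(\rho^{2-n}).
\]
The total area of the discs has the same expansion. If $T$ is area minimizing,
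the mass of $T_\rho$ is therefore at most $(k+1)|B_\rho|+o(1)$.

Assume instead that the fluxes vanish. By stationarity, $n$ times the mass of
$T_\rho$ is the integral of $z\cdot N$ over its boundary, where $N$ is the outer
unit conormal. On each end, $\nabla w=O(\rho^{-n})$, so that
\[
z\cdot N=\rho+w\cdot\partial_rw+O(\rho|\nabla w|^2)=\rho+O(\rho^{-n}).
\]
Hence the mass of $T_\rho$ is again $(k+1)|B_\rho|+o(1)$.

In both cases, the integral of the nonnegative function $1-\varphi(\vec T)$ over
$T$ vanishes. \qed

We translate $T$ so that its first end is asymptotic to $Q$. Denote by
$(x_j,m'_j)$, $1\leq j\leq k$, the data of its vertical ends, and by $X$ the set
of distinct points among the $x_j$. The key estimate compares $T$ with an
arbitrary solution.

\begin{proposition}\label{pr:main}
Let $U\in{\cal U}$ have residue $m(p)$ at each $p\in X$. Then
\begin{multline*}
\int_{\{x\notin X\}}\tr_TM_{D^2U(x)}\;d\|T\|\\
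\leq2\sigma\Big[\sum_{p\in X}m(p)+(n-2)\sum_jm'_j
-(n-1)\sum_jm(x_j)^{\frac1{n-1}}\,|m_j'|^\gamma\Big].
\end{multline*}
\end{proposition}

\pf Put $f:=2U(x)-x\cdot y$. Define $f_\e$ in the same way from a mollification
$U_\e$ of $U$. Since $U_\e$ is admissible, Lemma~\ref{le:trace} shows that the
trace of the Hessian of $f_\e$ on the tangent planes of $T$ is nonnegative.

We use the coordinate $t$ on the first end and the coordinate $y$ on the
vertical ends. In these coordinates the induced metrics are Euclidean up to
$O(|z|^{-n})$. Let $\chi_\rho$ be equal to $1$ on the compact part of $T$, and
equal on each end to a fixed radial cutoff function dilated by $\rho$. Since $T$
is stationary and its ends are smooth minimal submanifolds,
\[
\int\chi_\rho\,\tr_TM_{D^2U_\e}\,d\|T\|=\int_{\rm ends}f_\e\,\Delta\chi_\rho .
\]
As $\e\to0$, $f_\e$ converges to $f$ locally uniformly, and $D^2U_\e\to D^2U$ off
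$X$. By Fatou's lemma, the integral in the statement is at most the lower limit
of $\int f\,\Delta\chi_\rho$ as $\rho\to\infty$.

We compute this limit on each end. Constants contribute $0$, and linear
functions of $y$ contribute $O(\rho^{-1})$. A term $(c+o(1))\,r^{2-n}$, where $r$
is $|t|$ or $|y|$, contributes $-(n-2)\,\sigma c$ in the limit.

The first end of $T$ is the gradient graph of a function $u$. By
Lemma~\ref{le:balance}, the expansions (\ref{eq:infinity}) of $U$ and $u$ have
the coefficients $M=\sum_pm(p)$ and $M'=\sum_jm_j'$. On this end,
\[
f=2(U-q)-x\cdot\nabla(u-q)=-\Big(\frac{2M}{n-2}+M'+o(1)\Big)|t|^{2-n}.
\]
Its contribution is $\sigma\,(2M+(n-2)M')$.

On the $j$-th vertical end, $x-x_j=m'_j\,y/|y|^n+O(|y|^{-n})$. The expansion
(\ref{eq:U-pole}) holds also when the residue is $0$, and
$(n-1)\gamma=n-2$. Hence
\[
f=2U(x_j)-x_j\cdot y+\big(2\,a(m(x_j))\,|m'_j|^\gamma-m_j'+o(1)\big)\,|y|^{2-n}.
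\]
Its contribution is
$\sigma\big((n-2)\,m_j'-2(n-1)\,m(x_j)^{1/(n-1)}|m'_j|^\gamma\big)$. Adding the
contributions gives the result. \qed

\noindent{\bf Proof of Theorem~\ref{th:2} :} We apply
Proposition~\ref{pr:main} to the solution $U=U_m$ of
Proposition~\ref{pr:exist} with residues
\[
m(p):=\Big(\sum_{j\,:\,x_j=p}|m'_j|^\gamma\Big)^{1/\gamma}.
\]
Since $\frac1{n-1}+\gamma=1$, the right hand side becomes
\[
2\sigma(n-2)\sum_{p\in X}\Big(\sum_{j\,:\,x_j=p}m'_j-m(p)\Big).
\]
As $\gamma<1$, each term of this sum is nonpositive. It vanishes only if the
$m_j'$ with $x_j=p$ are nonnegative and at most one of them is nonzero. But the
left hand side is nonnegative, by Lemma~\ref{le:trace}. So both sides vanish.
In particular, $m(p)$ is the sum of the $m_j'$ with $x_j=p$.

By the equality case of Lemma~\ref{le:trace}, at each regular point of $T$ with
$x\notin X$, the tangent plane is either vertical or the graph of $D^2U(x)$.

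The current $T$ is area minimizing. By Almgren's theorem \cite{Alm}, its
singular set has Hausdorff dimension at most $n-2$. So each connected component
$Z$ of its regular set is a real analytic submanifold which defines a cycle.
There are two cases.

If all tangent planes of $Z$ are vertical, then $Z$ lies in a vertical plane.
Otherwise, $Z$ has a connected open subset on which $x\notin X$ and the tangent
planes are the graphs of $D^2U(x)$. There, $y-\nabla U(x)$ is constant. By
analyticity, $Z$ lies in a vertical translate of $\Sigma_m$.

By the constancy theorem, $T$ is a sum, with positive multiplicities, of
vertical planes and of vertical translates of $\Sigma_m$. Only one end of $T$ is
parallel to $Q$, and it is asymptotic to $Q$. So exactly one translate occurs,
and it is $\Sigma_m$ itself. Finally, $\Sigma_m$ was constructed from the poles
and residues of $T$ alone, which proves the last assertion. \qed

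Applied to gradient graphs, the theorem shows that $U_m$ is the only element of
${\cal U}$ with residues $m$. Applied to the Lawlor necks, it shows that they
are the $\Sigma_m$ with one pole.

\section{The family $\Sigma_m$ and its degenerations}

\begin{lemma}\label{le:cont}
If $m^i\to m$ in $[0,\infty)^k$, then $U_{m^i}\to U_m$ locally uniformly.
Moreover, the currents $\Sigma_{m^i}+\sum_{m^i_j=0}(x_j+P)$ converge to
$\Sigma_m+\sum_{m_j=0}(x_j+P)$.
\end{lemma}

\pf The functions $U_{m^i}$ lie between $q$ and a fixed barrier given by
Lemma~\ref{le:barrier}. By (A) and (\ref{eq:flux}), any limit belongs to
${\cal U}$ and has residues $m$. So it is $U_m$.

Call the currents $T_i$. By the monotonicity formula, their mass in a ball of
radius $\rho$ is at most $(k+1)|B_\rho|$. Any limit $T$ agrees with $\Sigma_m$
away from the planes $x_j+P$. By the constancy theorem,
$T=\Sigma_m+\sum_jn_j\,(x_j+P)$ for some integers $n_j$.

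Fix a small ball around $x_j$, and project to $P$ the part of $T_i$ which lies
above it. The boundary of this projection stays in a fixed compact set, and its
multiplicity is $1$ near infinity. So the multiplicity is $1$ outside a fixed
ball, and the same holds for $T$. Hence $n_j=0$ if $m_j>0$, and $n_j=1$ if
$m_j=0$. \qed

\noindent{\bf Proof of Theorem~\ref{th:1} (iii) :} The first assertion is a case
of Lemma~\ref{le:cont}. For the second, put $\lambda:=\e^{1/n}$. The rescaled
submanifold is the gradient graph of
\[
\tilde U_\e(x):=q(x)+\lambda^{-2}\,(U_{\e m}-q)(x_j+\lambda x).
\]
This function has residue $m_j$ at $0$, and its other poles tend to infinity.
By Lemma~\ref{le:barrier},
\[
0\geq\tilde U_\e-q\geq-C\sum_i\big(1+|x-(x_i-x_j)/\lambda|\big)^{-\nu}.
\]
So every limit belongs to ${\cal A}$, solves (\ref{eq:sl}) away from $0$, and
has residue $m_j$ there. Its gradient graph is the Lawlor neck with this
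residue. The convergence of the currents follows as in Lemma~\ref{le:cont}.
\qed

\noindent{\bf Proof of Theorem~\ref{th:3} :} On $\Sigma_m$, the form
$(y-Bx)\cdot dx$ is $d(U_m-q)$. Hence
\[
c_j=U_m(x_j)-q(x_j).
\]
The map $m\mapsto c$ is continuous by Lemma~\ref{le:cont}, and injective by
(\ref{eq:comp}). By invariance of domain, it is a homeomorphism from
$(0,\infty)^k$ onto an open set.

Let $m,m'\in(0,\infty)^k$ have periods $c,c'$, and let $0<\tau<1$. Apply
Lemma~\ref{le:lift} to $V:=(1-\tau)U_m+\tau U_{m'}$. The function $\hat V$ is
$U_{m''}$ for some $m''$, and it agrees with $V$ on $X$. By (\ref{eq:U-pole}),
\[
(m''_j)^{1/(n-1)}\geq(1-\tau)\,m_j^{1/(n-1)}+\tau\,(m'_j)^{1/(n-1)}>0 .
\]
So $m''\in(0,\infty)^k$, and its periods are $(1-\tau)c+\tau c'$. This proves
both the convexity and the concavity. \qed

\end{document}
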